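\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}\newcommand{\C}{\mathbf C}\newcommand{\Z}{\mathbf Z}
\newcommand{\SL}{\mathsf{SL}}\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\SU}{\mathsf{SU}}\newcommand{\SO}{\mathsf{SO}}
\newcommand{\Sp}{\mathsf{Sp}}\newcommand{\Spin}{\mathsf{Spin}}
\newcommand{\DF}{\mathcal{DF}}\newcommand{\AH}{\mathrm{AH}}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fz}{\mathfrak z}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[Self-bumping and non-local connectivity]{Self-bumping and non-local connectivity of deformation spaces in simple Lie groups}
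\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the space of discrete and faithful representations of a surface group of large genus, or of a free group of large rank, is not locally connected when the target is any simple Lie group of rank one other than $\SL(2,\R)$. The same holds for many targets of higher rank, including $\SU(p,q)$ and $\Sp(p,q)$. We also prove that Anosov representations self-bump in every non-compact simple Lie group not locally isomorphic to $\SL(2,\R)$, $\SL(3,\R)$ or $\Sp(4,\R)$. For $\PSL(2,\C)$ these phenomena were discovered by McMullen, Bromberg and Magid. Our proofs use geometric limits of cyclic groups, together with surface groups whose shape near a cusp can be prescribed.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a \emph{surface group}, that is, the fundamental group of a closed orientable surface of genus at least two, or a free group of finite rank at least two. Let $G$ be a connected, non-compact, linear Lie group with simple Lie algebra $\fg$. We write $\DF(\Gamma,G)$ for the space of discrete and faithful representations with the algebraic topology, and $\AH(\Gamma,G)$ for its quotient by conjugation. For a parabolic subgroup $P$, the $P$-Anosov representations form an open subset $\mathcal A_P\subset\AH(\Gamma,G)$. In rank one they are the convex cocompact representations. A component $\mathcal C$ of $\mathcal A_P$ \emph{self-bumps} at a point if every small enough neighbourhood of that point meets $\mathcal C$ in a disconnected set.

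For $G=\PSL(2,\C)$, the discrepancy between algebraic and geometric limits found by J\o rgensen \cite{Jor} has two striking consequences. Quasi-Fuchsian space self-bumps \cite{McM}, and its closure is not locally connected \cite{Bro,Mag}. Maloni and Pozzetti \cite{MP} constructed J\o rgensen sequences in real and complex hyperbolic spaces of higher dimension. They raised the prospect of carrying such consequences over to Anosov representations, while noting that many of the known proofs depend on deep results about $3$-manifolds. Our first theorem carries over both.

\begin{introthm}\label{A}
There is a universal constant $g_0$ with the following property. Assume that $\fg$ has a compact Cartan subalgebra or is of the form $\mathfrak{so}(p,q)$, and that $\fg$ is not isomorphic to $\mathfrak{sl}(2,\R)$ or $\mathfrak{sp}(4,\R)$. Let $\Gamma$ be a surface group of genus at least $g_0$ or a free group of rank at least $g_0$. Then there are a parabolic subgroup $P$, a component $\mathcal C$ of $\mathcal A_P$ and a point $[\rho]\in\overline{\mathcal C}$ such that:
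\begin{enumerate}
\item none of $\AH(\Gamma,G)$, $\overline{\mathcal A_P}$ and $\overline{\mathcal C}$ is locally connected at $[\rho]$;
\item $U\cap\mathcal C$ has infinitely many components for every small enough neighbourhood $U$ of $[\rho]$.
\end{enumerate}
\end{introthm}

The theorem covers every rank one symmetric space of non-compact type except the hyperbolic plane. In higher rank it covers, among others, $\SU(p,q)$, $\Sp(p,q)$, $\Sp(2n,\R)$ for $n\ge3$, and all non-compact real forms of $G_2$, $F_4$, $E_7$ and $E_8$. For the groups without a compact Cartan subalgebra, such as $\SL(n,\C)$, $\SL(n,\R)$ and $\SO_0(1,2n+1)$, we obtain self-bumping with no restriction on the genus.

\begin{introthm}\label{B}
Assume that $\fg$ has no compact Cartan subalgebra and is not isomorphic to $\mathfrak{sl}(3,\R)$. There is a parabolic subgroup $P$ with the following property. For every $\Gamma$ as above and every $n$, there are a component $\mathcal C$ of $\mathcal A_P$ and a point $[\rho]\in\overline{\mathcal C}$ such that $U\cap\mathcal C$ has at least $n$ components for every small enough neighbourhood $U$ of $[\rho]$.
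\end{introthm}

\begin{introcor}
If $G$ is not locally isomorphic to $\SL(2,\R)$, $\SL(3,\R)$ or $\Sp(4,\R)$, and $\Gamma$ has genus or rank at least $g_0$, then some component of some $\mathcal A_P\subset\AH(\Gamma,G)$ self-bumps.
\end{introcor}

The subgroup $P$ is explicit. For $\SU(p,q)$ it is the stabilizer of an isotropic line, and for $\SL(n,\C)$ it defines the projective Anosov representations. We do not decide local connectivity in the cases left out of Theorem \ref{A}, and we do not treat $\SL(3,\R)$ or $\Sp(4,\R)$.

The proofs concern an element $w\in\Gamma$ and the set of all limits of large powers $\sigma(w)^m$, as $\sigma$ tends to $\rho$ in $\DF(\Gamma,G)$. Local connectivity fails as soon as this set has an isolated compact piece. In $\PSL(2,\C)$ the set can be described by $3$-manifold methods, but no such description is available in general. Instead we construct $\rho$ so that one element $t$ occurs as a limit, while a closed hypersurface around $t$ is forbidden. Our main tool is a construction of surface groups from two sequences of frames, which we call \emph{necklaces}, describing the two sides of the curve $w$. A limit is forbidden whenever it moves a frame of one necklace close to a frame of the other, and there is enough freedom in the necklaces to forbid a whole hypersurface. To pass from rank one to $G$ we twist by an elliptic element with small centralizer.

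\subsection*{Outline of the paper}
Section \ref{s.back} contains background, the reduction to three groups of rank one, and an account of earlier work. Section \ref{s.jor} describes the cyclic groups we need. Section \ref{s.neck} introduces necklaces and proves a criterion for convex cocompactness. Theorems \ref{A} and \ref{B} are proved in Sections \ref{s.A} and \ref{s.B}.

\section{Background}\label{s.back}

\subsection{Three groups of rank one}
Throughout, $H$ is one of $\SL(2,\C)$, $\Spin(1,4)$ and $\SU(1,2)$, and $X$ is its symmetric space. Fix a metric on the compactification $\overline X$ and a left-invariant Riemannian metric on $H$. Let $N$ be the unipotent radical of the stabilizer of $\infty\in\partial X$. In the two \emph{real cases}, $N$ is $\C$ or $\R^3$. In the \emph{complex case}, $N=\C\times\R$ with
\[(z,r)(z',r')=(z+z',\,r+r'+\Im(\bar zz')),\]
and each $\mu\in\C^*$ defines an isometry $\delta_\mu$ of $X$, acting on $N$ by $(z,r)\mapsto(\mu z,|\mu|^2r)$.

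Map $\SL(2,\R)$ to $H$ through $\SL(2,\C)$ in the real cases and through $\SO(1,2)$ in the complex case. The image preserves a totally geodesic plane $\Pi$, and we fix $o\in\Pi$. Conjugation of $\SL(2,\R)$ by any element of $\mathsf{GL}(2,\R)$ is induced by an element of $H$. Let $u\in N$ be the image of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. In the complex case we normalize $u=(1,0)$.

\subsection{Discrete and Anosov representations}
We use the following form of Chuckrow's theorem.

\begin{prop}[{\cite[Lemma 1.1]{GM}}]\label{closed}
If $\Gamma$ is a surface group or a non-abelian free group of finite rank, then $\DF(\Gamma,G)$ is closed in $\mathrm{Hom}(\Gamma,G)$.
\end{prop}

Call a triple in $G$ \emph{free and discrete} if it is a free basis of a discrete subgroup. Such triples thus form a closed subset of $G^3$.

Let $\Theta$ be the set of simple restricted roots occurring in the nilradical of $P$. A representation $\sigma$ is $P$-Anosov if and only if each root in $\Theta$, evaluated on the Cartan projection of $\sigma(\gamma)$, grows at least linearly in the word length of $\gamma$ \cite{KLP,BPS}. Such a representation is discrete and faithful. Moreover each $\sigma(\gamma)\ne1$ is \emph{$P$-proximal}: the roots in $\Theta$ are positive on its Jordan projection \cite{GW}.

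\begin{prop}\label{levi}
Let $G$ be as in Theorem \ref{A} or \ref{B}. There are one of the three groups $H$, a homomorphism $\iota\colon H\to G$ with finite kernel, and an elliptic element $k\in G$ whose centralizer $Z_G(k)$ has Lie algebra $\fh\oplus\fz$, where $\fh$ is the Lie algebra of $\iota(H)$ and $\fz$ is central. Under the hypotheses of Theorem \ref{A}, $\fz$ is the Lie algebra of a compact torus. Under those of Theorem \ref{B}, $H=\SL(2,\C)$.
\end{prop}

\begin{proof}
For $\mathfrak{so}(1,2n)$, let $k$ act trivially on $\R^{1,4}$ and by a generic rotation on its complement. For $\mathfrak{so}(p,q)$ with $p,q$ odd, do the same with $\R^{1,3}$. In the other cases we use the roots of a maximally compact Cartan subalgebra $\mathfrak t\oplus\mathfrak a$; see \cite[Chapter VI]{Kna}.

Suppose $\mathfrak a=0$. Non-compactness of roots defines a non-trivial homomorphism from the root lattice to $\Z/2$. We claim that some subsystem of type $A_2$ contains a non-compact root. Types $A_1$ and $B_2$ have been excluded or treated already. In the other simply laced types and in $F_4$, every root lies in an $A_2$. In $B_n$ every long root does, and the long roots are all compact only for $\mathfrak{so}(1,2n)$. In $C_n$ every short root does, and the short roots generate the root lattice. In $G_2$ the long roots form an $A_2$ and generate a sublattice of index three. This proves the claim.

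For $G_2$, let $k\in\exp\mathfrak t$ correspond to a character of order three of the root lattice which is trivial on the long roots. Otherwise the span of the subsystem contains no further root, and we take $k=\exp Y$, where $Y\in\mathfrak t$ is small and is annihilated by exactly these six roots. In both cases $\fh=\mathfrak{su}(1,2)$ and $\fz\subset\mathfrak t$.

Suppose $\mathfrak a\neq0$. The Cartan involution acts non-trivially on a suitable set of simple roots. Since $\fg\ne\mathfrak{sl}(3,\R)$, it exchanges two non-adjacent ones. Let $Y\in\mathfrak t$ be annihilated by these two, with all other simple roots taking one small non-zero imaginary value on $Y$. Then $k=\exp Y$ gives $\fh=\mathfrak{sl}(2,\C)$.

In all cases $\iota$ exists because $G$ is linear.
\end{proof}

Let $\xi\in\fh$ generate the unit speed translation along a geodesic of $X$. Let $P$ be the parabolic subgroup whose Lie algebra is the sum of the non-negative eigenspaces of $\ad\xi$. Given homomorphisms $\sigma\colon\Gamma\to H$ and $\chi\colon\Gamma\to\Z$, define
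\[\sigma^\chi(\gamma)=\iota(\sigma(\gamma))\,k^{\chi(\gamma)}.\]
The Cartan projection of this element is within bounded distance of $d(o,\sigma(\gamma)o)\,\xi$. Hence \emph{$\sigma^\chi$ is $P$-Anosov whenever $\sigma$ is convex cocompact}.

\subsection{Deformation spaces in $\PSL(2,\C)$}
Anderson and Canary \cite{AC} used J\o rgensen sequences to wrap a manifold around a cusp of its geometric limit. McMullen \cite{McM} deduced self-bumping from their construction, and Bromberg and Holt \cite{BH} extended this to manifolds containing a suitable essential annulus. The sequences in Section \ref{s.B} are of this wrapping type. What is new there is that they remain separated inside $G$.

Bromberg \cite{Bro} proved that the space of punctured torus groups is not locally connected, and Magid \cite{Mag} treated closed surfaces of every genus $g\ge2$. The principle that a bounded component in the set of possible geometric limits destroys local connectivity is Bromberg's. Their proofs use drilling and filling theorems, and classification or density theorems for Kleinian groups. None of these is used here.

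Building surface groups along prescribed curves at infinity goes back at least to Gromov, Lawson and Thurston \cite{GLT}. Proposition \ref{cc} is related to the Dehn filling theorems of McMullen \cite{McM2} and Weisman \cite{Wei}. We prove it directly, since we need uniformity in the genus. For a different kind of degeneration of Anosov representations, see Bobb and Farre \cite{BF}.

\section{J\o rgensen sequences and screw motions}\label{s.jor}

We first record a continuous version of the sequences of \cite{Jor,MP}. Limits of isometries are understood modulo the centre of $H$.

\begin{prop}\label{jor}
Let $w_0\ne1$ be central in $N$. Let $t\in N$ be linearly independent of $w_0$ in the real cases, and of the form $(z_0,0)\neq1$ in the complex case. There is a continuous family of loxodromic elements $v_T\in H$, defined for large real $T$ and converging to $w_0$ in $H$, such that:
\begin{enumerate}
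\item $v_T^T\to t$ as $T\to\infty$ through the integers;
\item if $T_j\to\infty$ and $|n_j|\to\infty$, then along a subsequence either $v_{T_j}^{n_j}o\to\infty$, or $v_{T_j}^{n_j}\to w_0^rt^p$ with $r\in\R$ and $p\in\Z\setminus\{0\}$. If the $T_j$ are integers, so is $r$.
\end{enumerate}
\end{prop}

\begin{proof}
In the real cases we work in a copy of $\SL(2,\C)$ in which $w_0$ and $t$ are the translations by $1$ and $\tau\notin\R$. Set $\lambda=2\pi i/(T-\tau)$ and define $v_T$ so that
\[v_T^n(z)=e^{n\lambda}z+(e^{n\lambda}-1)/\lambda.\]
If the translation part diverges, then $v_T^no\to\infty$. If it stays bounded, then $n\lambda=2\pi ip+O(\lambda)$ with $p\in\Z$, that is, $n-pT+p\tau$ is bounded. So $p$ and $n-pT$ are bounded, and $v_T^n$ subconverges to the translation by $r+p\tau$, where $r=\lim(n-pT)$.

In the complex case let $w_0=(0,\omega)$. For $\zeta\in\C$ we have
\begin{equation}\label{conj}
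(\zeta,0)\,\delta_\mu\,(\zeta,0)^{-1}=\big((1-\mu)\zeta,\,-|\zeta|^2\Im\mu\big)\,\delta_\mu .
\end{equation}
Let $v_T^n$ be this element for $\mu=e^{n\lambda}$, where
\[\varrho=\sqrt{\frac{|\omega|T}{2\pi}},\qquad \zeta=-\varrho\frac{z_0}{|z_0|},\qquad\lambda=\frac{|z_0|}{\varrho T}-\frac{i\omega}{\varrho^2}.\]
Write $n=pT+r$ with $p\in\Z$ and $|r|\le T/2$. Then $n\lambda\equiv n|z_0|/(\varrho T)-i\omega r/\varrho^2$ modulo $2\pi i$. If the translation part of \eqref{conj} stays bounded, then $\mu-1=O(\varrho^{-1})$ and $\Im\mu=O(\varrho^{-2})$. So $p$ and $r$ are bounded, and $v_T^n$ subconverges to $(pz_0,r\omega)$.

In both cases $p=0$ forces $n$ to be bounded. Taking $n=1$ and $n=T$ gives the two stated limits.
\end{proof}

In the complex case $u$ is not central in $N$, so we approximate it by a screw motion with a central power.

\begin{prop}\label{helix}
For every $\eta>0$ there are a one-parameter subgroup $(h^r)$ of $H$ and an integer $L\ge1$ such that $c=h^L$ is a non-trivial central element of $N$, the element $h$ is within $\eta/4$ of $u$, and $h^ro$ is within $\eta/4$ of $u^ro$ in $\overline X$ for all $r\in\R$.
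\end{prop}

\begin{proof}
In the real cases take $h=u$ and $L=1$. In the complex case set $\epsilon=6\pi/L$ and
\[h^r=\Big(\frac{i(1-e^{i\epsilon r})}{\epsilon},\ \frac{\epsilon r-\sin\epsilon r}{\epsilon^2}\Big)\,\delta_{e^{i\epsilon r}}.\]
By \eqref{conj} this is a one-parameter group of isometries. Its lift to $H$ satisfies $h^L=(0,L/\epsilon)$, since the centre of $H$ has order three. As $L\to\infty$ we have $h^r\to u^r$ locally uniformly in $r$. The first coordinate has modulus at least $2|r|/\pi$ if $|\epsilon r|\le\pi$. Otherwise the second has modulus at least $(\pi-1)/\epsilon^2$. So $h^ro$ and $u^ro$ are both close to $\infty$ when $|r|$ and $L$ are large.
\end{proof}

\section{Surface groups from necklaces}\label{s.neck}

In this section we deform cyclic covers of a fixed cusped surface, prescribing independently what happens along its two cusps.

\subsection{The construction}\label{ss.constr}
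For $\kappa>4$ consider
\[x=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad y=\begin{pmatrix}1&0\\\kappa&1\end{pmatrix},\qquad q=\begin{pmatrix}0&\kappa^{-1/2}\\\kappa^{1/2}&0\end{pmatrix}.\]
The group $\langle x,y\rangle$ uniformizes a pair of pants with two cusps and geodesic boundary $yx^{-1}$, of trace $2-\kappa$. Conjugation by the reflection $q$ exchanges $x$ and $y$. Glue a one-holed hyperbolic surface of genus $e\ge1$ to the boundary. The boundary of such a surface has negative trace in any lift to $\SL(2,\R)$, its relative Euler number being odd. We obtain a lattice $F<\SL(2,\R)$ with free basis $x,a_1,b_1,\dots,a_e,b_e$, in which $y=\prod[a_i,b_i]\,x$.

If $e=1$ we write $a,b$ for $a_1,b_1$. In that case we choose the one-holed torus and the twist symmetrically, so that $q$ also exchanges $a$ and $b$. We regard $F$ as a subgroup of $H$, with $x=u$, and use the letter $q$ for an element of $H$ inducing the same conjugation.

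Let $\mathcal G_M$ be the graph with vertex set $\Z/M$, an edge $x_n$ from $n$ to $n+1$, and loops $a_{n,i},b_{n,i}$ at $n$. It is a cyclic cover of the rose of $F$. Set
\[y_n=\textstyle\prod_i[a_{n,i},b_{n,i}]\,x_n,\qquad w=x_0\cdots x_{M-1},\qquad w'=y_0\cdots y_{M-1}.\]
Gluing together the two ends of the corresponding cyclic cover of $F\backslash\Pi$ gives the surface group
\[\Gamma_M=\langle\,\pi_1(\mathcal G_M,0),\ s\mid sw's^{-1}=w\,\rangle\]
of genus $Me+1$. Let $\chi\colon\Gamma_M\to\Z$ count crossings of the edge $x_0$ with sign, with $\chi(s)=0$. Then $\chi(w)=1$.

\begin{defn}
A \emph{pair of necklaces} of length $M$ and holonomy $v\in H$ consists of sequences $(\alpha_n)_{n\in\Z}$ and $(\beta_n)_{n\in\Z}$ in $H$ with $\alpha_0=1$, $\alpha_{n+M}=v\alpha_n$ and $\beta_{n+M}=v\beta_n$. It is \emph{$\eta$-good} if for all $n,n'$:
\begin{enumerate}
\item[(i)] $\alpha_n^{-1}\alpha_{n+1}$ and $\beta_n^{-1}\beta_{n+1}$ are within $\eta$ of $u$;
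\item[(ii)] in $\overline X$, the points $\alpha_n^{-1}\alpha_{n'}o$ and $\beta_n^{-1}\beta_{n'}o$ are within $\eta$ of $u^{n'-n}o$, and the points $\alpha_n^{-1}\beta_{n'}o$ and $\beta_n^{-1}\alpha_{n'}o$ are within $\eta$ of $\infty$.
\end{enumerate}
\end{defn}

Given such a pair, label $x_n$ by $\alpha_n^{-1}\alpha_{n+1}$. Suppose that the loops at $n$ are labelled by elements of $H$ in such a way that the product of the labels along $y_n$ is $q\beta_n^{-1}\beta_{n+1}q^{-1}$. Together with $s\mapsto\beta_0q^{-1}$, the labels define a representation $\sigma\colon\Gamma_M\to H$ with $\sigma(w)=v$.

Labels for the loops can be chosen continuously, as follows. The product of commutators $H^{2e}\to H$ is a submersion at every tuple with finite centralizer \cite{Gol}. This applies to $(a_i,b_i)$ unless $H=\Spin(1,4)$. In that case replace $b_1$ by $b_1z$, where $z\in\SL(2,\C)$ is a small non-trivial rotation about the axis of $a_1$. The commutator is unchanged. The traces of $b_1z$ and $a_1b_1z$ are not both real, so the new tuple generates a real Zariski dense subgroup of $\SL(2,\C)$ and has finite centralizer in $H$.

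Thus for every $\delta>0$ there is a continuous local section near $yx^{-1}$, with values within $\delta$ of $(a_i,b_i)$. We always label the loops using such a section. If $\eta$ is small enough in terms of $\delta$, each label of an $\eta$-good pair is then within $\delta$ of the corresponding generator of $F$.

\subsection{A criterion for convex cocompactness}

\begin{prop}\label{cc}
If $\delta$ and $\eta$ are small enough, independently of $M$, then every $\eta$-good pair with loxodromic holonomy defines a faithful convex cocompact representation of $\Gamma_M$.
\end{prop}

\begin{proof}
Let $\mathcal Y=\Gamma_M\times_{\pi_1(\mathcal G_M)}\widetilde{\mathcal G}_M$. This is a disjoint union of trees, with a base vertex $*$. The labels define a $\sigma$-equivariant map $f$ from its vertices to $H$, with $f(*)=1$. Each vertex lies on an \emph{$x$-line} and a \emph{$y$-line}, the bi-infinite sequences of vertices reached by following the paths $x_n$, respectively $y_n$. On the $x$-line through $*$ the values of $f$ are the $\alpha_n$. On the $y$-line through $s*$ they are the $\beta_nq^{-1}$. We call these two lines \emph{paired}, and extend the pairing equivariantly.

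Each tree is a copy of the Cayley tree of $F$. Attach to it a copy of $\Pi$, placing the vertices at the orbit $Fo$. The cusp points of this plane correspond to the lines of the tree. Choose an $F$-invariant family of disjoint open horoballs missing $Fo$. There is $C$, depending only on these choices, such that every point outside the horoballs is within $C$ of a vertex, and every point on the boundary of a horoball is within $C$ of a vertex of the corresponding line.

Glue the planes at the cusp points of paired lines. The gluing pattern is the Bass--Serre tree of $\Gamma_M$. So any two vertices are joined by a path $\Lambda$ consisting of geodesics in distinct planes which meet at cusp points. Fix a number $Q$, large compared with $C$. Starting from the initial point, mark points along $\Lambda$: each new mark is the first point outside the horoballs at distance at least $Q$ from the previous mark. (Distance across a cusp point is infinite.) Stop when less than $Q$ remains. Choose a vertex $\mathsf v_i$ within $C$ of the $i$-th mark, and put $o_i=f(\mathsf v_i)o$.

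Identify the plane of $\mathsf v_i$ with $\Pi$ by an element of $F$, so that $\mathsf v_i$ is at $o$. Let $p^\pm\in\overline\Pi$ be the position of $\mathsf v_{i\pm1}$ if that vertex is in the same plane. Otherwise let $p^\pm$ be the cusp point through which $\Lambda$ goes towards it. Since $\Lambda$ is geodesic in this plane, distances and Gromov products satisfy
\begin{equation}\label{model}
d(o,p^\pm)\ge Q-2C,\qquad (p^-|p^+)_o\le3C.
\end{equation}

We claim that $f(\mathsf v_i)^{-1}o_{i\pm1}$ is arbitrarily close to $p^\pm$ in $\overline X$ if $\delta$ and $\eta$ are small in terms of $Q$. If the two marks are at distance $Q$, the two vertices are joined by a path of bounded length in one tree, and the claim follows from the bound on the labels. Otherwise $\Lambda$ crosses a horoball, or two paired horoballs, entering and leaving within distance $Q$ of the two marks. Then
\[f(\mathsf v_i)^{-1}f(\mathsf v_{i\pm1})=f_1\,\gamma_n^{-1}\gamma'_{n'}\,f_2,\qquad\gamma,\gamma'\in\{\alpha,\beta\},\]
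where $f_1,f_2$ are close to elements $f_1^0,f_2^0$ of a finite set depending only on $Q$. Here $p^\pm=f_1^0u^{n'-n}f_2^0o$ if $\gamma=\gamma'$, and $p^\pm=f_1^0\infty$ if not. When $\gamma=\gamma'$ and $|n'-n|$ is bounded, we again use the bound on the labels. In the remaining cases, (ii) shows that both points are close to $f_1^0\infty$. This proves the claim.

Gromov products extend continuously to $\overline X$. So \eqref{model} gives, for small $\delta$ and $\eta$,
\[d(o_i,o_{i+1})\ge Q-2C-1,\qquad(o_{i-1}|o_{i+1})_{o_i}\le3C+1.\]
As $Q$ is large, the local-to-global principle for broken geodesics in a hyperbolic space \cite[Chapter 5]{GH} yields $d(o_0,o_j)\ge\frac12\sum_{i<j}d(o_i,o_{i+1})$.

Finally, connect $\mathcal Y$ by adding the orbit of an edge from $*$ to $s*$. The result is quasi-isometric to $\Gamma_M$. Because $v$ is loxodromic, $d(\gamma_no,\gamma'_{n'}o)$ grows linearly in $|n'-n|$. So the graph distance from $\mathsf v_i$ to $\mathsf v_{i+1}$ is at most a constant, depending on $\sigma$, times $d(o_i,o_{i+1})$. Hence the orbit map of $\sigma$ is a quasi-isometric embedding.
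\end{proof}

\subsection{Slowly varying necklaces}
Fix $\delta,\eta$ as in Proposition \ref{cc}, and then $h,L,c$ as in Proposition \ref{helix}. Let $Z$ be the identity component of the centralizer of $c$ in $H$. It equals $N$ if $H=\SL(2,\C)$, and is the extension of $N$ by a circle of rotations otherwise. It contains $(h^r)$, and the one-parameter subgroup $(c^r)$ of $N$ is central in it.

The group $Z$ acts by Euclidean isometries on $E=N/(c^r)$, which is a line if $H=\SL(2,\C)$ and a plane otherwise. Let $|z|$ be the distance by which $z\in Z$ moves the origin of $E$. The sets $\{|z|\le\mathrm{const}\}$ are compact modulo $\langle c\rangle$. Since $|h^r|$ is bounded, we can fix $R>0$ such that
\begin{equation}\label{far}
h^{-r}zh^{r'}o\ \text{ is within $\eta/4$ of $\infty$ whenever }|z|\ge R.
\end{equation}

Let $t$ be as in Proposition \ref{jor} for $w_0=c$. A pair $(A,B)\in Z\times Z$ is \emph{$t$-separated} if
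\[|A^{-1}t^pB|\ge2R\quad(p\in\Z),\qquad |A^{-1}t^pA|,\ |B^{-1}t^pB|\ge2R\quad(p\in\Z\setminus\{0\}).\]
Consider a path $(A,B)\colon\R\to Z\times Z$ of period $KL$, where $K$ is a positive integer, with $A(0)=1$. Consider also real numbers $\nu_n$ with $\nu_0=0$ and $\nu_{n+M}=\nu_n+KL$. Then
\begin{equation}\label{slow}
\alpha_n=A(\nu_n)h^{\nu_n},\qquad\beta_n=B(\nu_n)h^{\nu_n}
\end{equation}
is a pair of necklaces with holonomy $w_0=c^K$. Its \emph{$T$-filling} is the pair with the same terms for $0\le n<M$, but with the holonomy $v_T$ of Proposition \ref{jor}.

\begin{prop}\label{fill}
For every compact set $\mathcal K$ of $t$-separated pairs there is $\epsilon>0$ with the following property. Suppose that $(A,B)$ is $\epsilon$-Lipschitz with values in $\mathcal K$, and that $|\nu_{n+1}-\nu_n-1|\le\epsilon$ for all $n$. Then \eqref{slow} defines a representation $\sigma_\infty$. For large integers $T$, the $T$-filling defines a convex cocompact representation $\sigma_T$, and $\sigma_T\to\sigma_\infty$.

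If $(A,B)$ is homotopic to a constant through such paths, then all $\sigma_T$ with $T$ large lie in one component of the space of convex cocompact representations.
\end{prop}

\begin{proof}
We first show that, for small $\epsilon$, condition (i) holds with $\eta/2$ and
\begin{equation}\label{est}
\gamma_n^{-1}t^p\gamma'_{n'}o\ \text{ is within $\eta/2$ of }\
\begin{cases}u^{n'-n}o&\text{if $\gamma=\gamma'$ and $p=0$,}\\ \infty&\text{otherwise,}\end{cases}
\end{equation}
for all $\gamma,\gamma'\in\{\alpha,\beta\}$. Write $\nu=\nu_n$, $\nu'=\nu_{n'}$ and
\[\gamma_n^{-1}t^p\gamma'_{n'}=h^{-\nu}\,C(\nu)^{-1}t^pC'(\nu')\,h^{\nu'},\qquad C,C'\in\{A,B\}.\]
Since $h^L=c$ is central in $Z$, this element has the form $z_1t^pc^jz_2$, with $z_1,z_2$ in a fixed compact subset of $Z$ and $|j-(\nu'-\nu)/L|\le1$. So \eqref{est} holds once $|p|+|n'-n|$ exceeds a constant independent of $\epsilon\le1/2$.

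Below that constant, $C'(\nu')$ is close to $C'(\nu)$ when $\epsilon$ is small. If $\gamma=\gamma'$ and $p=0$, the element is close to $h^{n'-n}$, because conjugation by $h^\nu$ on $Z$ depends only on $\nu$ modulo $L$. Proposition \ref{helix} then gives (i) and \eqref{est}. Otherwise separation gives $|C(\nu)^{-1}t^pC'(\nu')|\ge R$, and we apply \eqref{far}.

The $T$-fillings satisfy (i) for large $T$, and $\sigma_T\to\sigma_\infty$, because $v_T\to w_0$. Suppose that (ii) fails along integers $T_j\to\infty$. After passing to a subsequence, it fails at points $\gamma_n^{-1}v_{T_j}^{l_j}\gamma'_{n'}o$ with $\gamma,\gamma'$ and $0\le n,n'<M$ fixed. If $l_j$ is bounded, this contradicts \eqref{est} with $p=0$. If $|l_j|\to\infty$, Proposition \ref{jor} shows that the points subconverge to $\infty$, or to $\gamma_n^{-1}t^p\gamma'_{n'+rM}o$ with $p\ne0$. The points to which (ii) compares them converge to $\infty$. This again contradicts \eqref{est}. So Proposition \ref{cc} applies.

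By compactness, the same argument works uniformly along a homotopy. For a constant path it works for all large real $T$: multiplication by $w_0^r$ does not change $|\cdot|$, so \eqref{far} applies to $\gamma_n^{-1}w_0^rt^p\gamma'_{n'}$ for every real $r$ when $p\neq0$. We can therefore join $\sigma_T$ to $\sigma_{T'}$ by contracting the path, varying $T$, and undoing the contraction.
\end{proof}

We pass to free groups by restriction. A finitely generated subgroup of infinite index in $\Gamma_M$ is free and quasiconvex, so convex cocompact representations restrict to convex cocompact ones. By Klein combination, such a subgroup is contained in free subgroups of $\Gamma_M$ of every larger finite rank.

\section{Failure of local connectivity}\label{s.A}

We now prove Theorem \ref{A}. Let $H,\iota,k$ be given by Proposition \ref{levi}, and take $e=1$.

\subsection{Forbidden limits}
The triple $(a,b,a)$ is not free and discrete. By Proposition \ref{closed}, if $\delta$ was chosen small enough, there is a bounded symmetric open neighbourhood $V$ of $1$ in $Z$ such that
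\begin{equation}\label{V}
(a',\ b',\ zq^{-1}b''qz^{-1})\ \text{ is not free and discrete}
\end{equation}
whenever $z\in V$, $a'$ is within $\delta$ of $a$, and $b',b''$ are within $\delta$ of $b$.

Let $\Gamma$ be $\Gamma_M$, or a finitely generated subgroup containing $\pi_1(\mathcal G_M)$ and $s\pi_1(\mathcal G_M)s^{-1}$. These two groups generate a free group of rank $4M+1$. Given necklaces as in Proposition \ref{fill}, put $\rho=\sigma_\infty^\chi|_\Gamma$. It lies in $\DF(\Gamma,G)$ by Proposition \ref{closed}. Define the closed set
\[\mathcal T=\Big\{\lim_j\rho_j(w)^{m_j}\ \Big|\ \rho_j\in\DF(\Gamma,G),\ \rho_j\to\rho,\ m_j\to\infty\Big\}\subset G.\]
Its elements commute with $\rho(w)=\iota(w_0)k$, and hence with the Jordan components $\iota(w_0)$ and $k$. Let $\pi\colon Z_G(k)\to\mathrm{Aut}(\fh)$ be the adjoint action. This map is proper, since $\fz$ is compact and $Z_G(k)$ has finitely many components. The set $\pi(\mathcal T)$ lies in the centralizer of $\Ad w_0$, whose identity component is $\Ad Z$.

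\begin{prop}\label{forbid}
Let $z\in Z$. If $z^p\alpha_n\in\beta_{n'}V$ for some $p,n,n'\ge0$, then $\Ad z\notin\pi(\mathcal T)$.
\end{prop}

\begin{proof}
Let $\hat a,\hat b\in\pi_1(\mathcal G_M,0)$ be the loops $a_{n,1},b_{n,1}$ conjugated by the path $x_0\cdots x_{n-1}$. Let $\check b$ be the loop $b_{n',1}$ conjugated by $y_0\cdots y_{n'-1}$. These elements lie in $\ker\chi$, which meets $\langle w\rangle$ and $\langle w'\rangle$ trivially. By Britton's lemma, for every $l$ the triple
\[(\hat a,\ \hat b,\ w^{-l}s\check bs^{-1}w^{l})\]
is a free basis of a subgroup of $\Gamma$.

Suppose that $\rho_j\to\rho$ in $\DF(\Gamma,G)$ and that $\rho_j(w)^{m_j}$ converges to an element of $\pi^{-1}(\Ad z)$. Apply $\rho_j$ to the triple with $l=pm_j$. By Proposition \ref{closed}, the limit is free and discrete. This limit is the image under $\iota$ of
\[\big(\alpha_na'\alpha_n^{-1},\ \ \alpha_nb'\alpha_n^{-1},\ \ z^{-p}\beta_{n'}q^{-1}b''q\beta_{n'}^{-1}z^p\big),\]
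where $a',b',b''$ are the labels of the three loops. As $\alpha_n^{-1}z^{-p}\beta_{n'}\in V$, conjugating by $\alpha_n^{-1}$ contradicts \eqref{V}.
\end{proof}

\subsection{Enclosing a limit}

\begin{prop}\label{cage}
For every large enough $M$ there are $t$, necklaces of length $M$ satisfying all the hypotheses of Proposition \ref{fill} (including the homotopy condition), and a bounded open neighbourhood $\mathcal O$ of $1$ in $Z$, such that $\Ad(t\,\partial\mathcal O)$ is disjoint from $\pi(\mathcal T)$.
\end{prop}

\begin{proof}
We define an open set $\Omega\ni1$ and a connected subset $\Delta\subset\partial\Omega$, both invariant under $(c^r)$. If $\dim E=2$, let
\[\Omega=\{|z|<2R\},\qquad\Delta=\{|z|=2R\}.\]
If $\dim E=1$, so that $Z=\C$ with $c$ corresponding to $1$, let
\[t=4Ri,\qquad\Omega=\{-R<\Im z<2R\},\qquad\Delta=\{\Im z=2R\}.\]
In the second case, returning to multiplicative notation, every $z\in\partial\Omega\setminus\Delta$ satisfies $(tz)^2\in t\Delta$.

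By compactness modulo $\langle c\rangle$, there are finitely many $D_i\in\Delta$ and $z_i\in\overline\Omega$ with
\[\Delta\subset\bigcup_iD_i\langle c\rangle V,\qquad\overline\Omega\subset\bigcup_iz_i\langle c\rangle V.\]
Fix $D_*\in\Delta$. In $Z\times\Delta$ choose smooth arcs from $(1,D_*)$ to each $(1,D_i)$ and to each $(z_iD_*^{-1},D_*)$. Let $\mathcal K$ be the set of pairs $(A,tAD)$ with $(A,D)$ on one of these arcs.

If $\dim E=1$ these pairs are $t$-separated, since $Z$ is abelian and $|t^pD|=|4p+2|R$. If $\dim E=2$ we choose $t$ now, with $|t|$ so large that $|A_1^{-1}t^pA_2|\ge2R$ for all $p\ne0$, all $(A,D)$ on the arcs, and $A_1,A_2\in\{A,AD\}$. Since $|D|=2R$, the pairs are again $t$-separated. Let $\epsilon$ be given by Proposition \ref{fill}.

Given positive integers $J,J'$, we define a path $(A,D)$ starting from $(1,D_*)$ at time $0$. For each arc in turn, it rests at $(1,D_*)$ for time $J'L$, runs along the arc in time $JL$, rests at the far end for time $J'L$, and runs back in time $JL$. It finishes with one more rest of length $J'L$, at a time $S$. Put $B=tAD$. Fix $J$ so large that $(A,B)$ is $\epsilon$-Lipschitz; this does not depend on $J'$, which we choose below.

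For $M$ large compared with $S$, let $K=\lfloor M/L\rfloor$. Extend the path by a constant to $[0,KL]$, and then periodically. Set $\nu_n=n$ for $0\le n\le S$, and interpolate linearly up to $\nu_M=KL$. The hypotheses of Proposition \ref{fill} hold, and shortening all the excursions gives the homotopy to a constant.

If $n,n'\in[0,S]$ are multiples of $L$ and $A(n)=1$, then $\alpha_n$ is central in $Z$ and $\beta_{n'}\alpha_n^{-1}=B(n')c^{(n'-n)/L}$. First take $n,n'$ in the rest at $(1,D_i)$. Then take $n'$ in the rest at $(z_iD_*^{-1},D_*)$, and $n$ in the preceding or the following rest. Proposition \ref{forbid} shows that $\Ad z\notin\pi(\mathcal T)$ whenever a positive power of $z$ lies in one of the sets
\begin{equation}\label{sets}
tD_ic^lV\quad(|l|\le J'),\qquad\qquad tz_ic^lV\quad(J\le|l|\le J+J').
\end{equation}

Choose a continuous function $\psi\colon Z\to\R$ with $\psi(1)=0$ and $\psi(zc^r)=\psi(z)+r$. Let $C$ bound $|\psi|$ on all the sets $z_iV$, and define
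\[\mathcal O=\{z\in\Omega:|\psi(z)|<J+C\}.\]
This bounded set does not depend on $J'$. Let $z\in\partial\mathcal O$. If $|\psi(z)|=J+C$, then $z\in z_ic^lV$ with $J\le|l|\le J+2C$. Otherwise $z\in\partial\Omega$, and $tz$ or $(tz)^2$ lies in a fixed compact subset of $t\Delta$. So if $J'$ is large enough, $tz$ or $(tz)^2$ lies in one of the sets \eqref{sets} for every $z\in\partial\mathcal O$.
\end{proof}

The lower bound on $M$ depends only on $H$. Since there are only three groups $H$, we obtain a constant $g_0$ such that every surface group of genus at least $g_0$, and every free group of rank at least $g_0$, occurs as $\Gamma$.

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{A}]
Use the necklaces of Proposition \ref{cage}, and put $\rho_m=\sigma_m^\chi|_\Gamma$. By Proposition \ref{fill}, for large $m$ these representations lie in one component $\mathcal C$ of $\mathcal A_P$, and they converge to $\rho$. By Proposition \ref{cage},
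\[\mathcal T_0=\mathcal T\cap\pi^{-1}\Ad(t\mathcal O)=\mathcal T\cap\pi^{-1}\Ad(t\overline{\mathcal O})\]
is compact and open in $\mathcal T$. Since $\pi(\rho_m(w)^m)=\Ad v_m^m\to\Ad t$, the sequence $\rho_m(w)^m$ is bounded and accumulates only in $\mathcal T_0$.

To deal with conjugation, we check that $\rho(\Gamma)$ fixes no point in the visual boundary of the symmetric space of $G$. The stabilizer of such a point is parabolic, so it would contain the semisimple part $k$ of $\rho(w)$. The point would then lie in the boundary of the fixed set of $k$. As $\fz$ is compact, this fixed set is a copy of $X$, on which $\rho(\Gamma)$ acts as a non-elementary discrete group. This is a contradiction.

Representations with no fixed point at infinity form an open set, and $G$ acts properly on it. Indeed, if $\rho'_j\to\rho'$ and $g_j\rho'_jg_j^{-1}$ is bounded with $g_j\to\infty$, then convexity of displacement functions shows that the generators of $\rho'$ have bounded displacement along a ray. So the centralizer $C_\rho$ of $\rho$ is compact, and Palais's slice theorem \cite{Pal} applies. It gives a $C_\rho$-invariant set $\mathcal S\ni\rho$ such that $G\times_{C_\rho}\mathcal S$ maps homeomorphically onto an open subset of $\DF(\Gamma,G)$. In particular $\mathcal S/C_\rho$ is a neighbourhood of $[\rho]$ in $\AH(\Gamma,G)$. After conjugating by elements tending to $1$, we may assume that $\rho_m\in\mathcal S$.

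The group $C_\rho$ preserves $\mathcal T$ by conjugation. The union of the conjugates of $\mathcal T_0$ is therefore compact and open in $\mathcal T$. So $\mathcal T_0$ has a bounded, $C_\rho$-invariant open neighbourhood $W\subset G$ with $\partial W\cap\mathcal T=\emptyset$. By the definition of $\mathcal T$, after shrinking $\mathcal S$ we have $\sigma(w)^m\notin\partial W$ for all $\sigma\in\mathcal S$ and all $m$ larger than some $m_0$. Hence
\[\mathcal B_m=\{\sigma\in\mathcal S:\sigma(w)^m\in W\}/C_\rho\]
is open and closed in $\mathcal S/C_\rho$. For large $m$ it contains $[\rho_m]$, and it does not contain $[\rho]$ because $\rho(w)^m\to\infty$.

Thus no subset of $\AH(\Gamma,G)$ containing $[\rho]$ and the points $[\rho_m]$ is locally connected at $[\rho]$, which proves (1). Each $\mathcal B_m$ is closed and misses $[\rho]$, so it contains only finitely many of the points $[\rho_l]\in\mathcal C$. This proves (2).
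\end{proof}

\section{Self-bumping in every genus}\label{s.B}

We finally prove Theorem \ref{B}. Here $H=\SL(2,\C)$, and we write $u^z$ for the translation by $z\in\C$. The algebra $\fz$ may now have a non-zero split part $\fz_s$, along which powers of $\sigma(w)$ could escape. We first show that the Anosov condition controls this.

\subsection{Aligned elements}
The generalized $1$-eigenspace of $\Ad(\iota(u)k)$ is $\fh\oplus\fz$. It follows that
\[G\times H\times\fz\to G,\qquad(f,v,\zeta)\mapsto g=f\,\iota(v)\exp(\zeta)k\,f^{-1}\]
is a submersion at $(1,u,0)$. So every $g$ near $\iota(u)k$ has this form, with $(f,v,\zeta)$ near $(1,u,0)$ and depending continuously on $g$. Let $e^{\pm\lambda/2}$ be the eigenvalues of $v$, with $\lambda$ small. Put $\ell=|\Re\lambda|$, and let $\zeta_s\in\fz_s$ be the split part of $\zeta$.

Let $(\mu,\varphi)\in\R\times\fz_s^*$ run over the joint eigenvalues of $\ad\xi$ and $\ad\fz_s$ on $\fg$. This set is invariant under negation. The Weyl group of $H$ shows that it is also invariant under $\mu\mapsto-\mu$, and hence under $\varphi\mapsto-\varphi$.

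\begin{defn}
The element $g$ is \emph{aligned} if $\ell>0$ and $|\varphi(\zeta_s)|<\ell|\mu|$ whenever $\mu\ne0$. In that case we set $\Phi(g)=|\Im(2\pi i/\lambda)|=2\pi\ell/|\lambda|^2$.
\end{defn}

\begin{prop}\label{aligned}
Near $\iota(u)k$, being aligned and the value of $\Phi$ depend only on the conjugacy class of $g$. Being aligned is an open and closed condition among $P$-proximal elements. Aligned elements satisfy $\|\zeta_s\|=O(\ell)$.
\end{prop}

\begin{proof}
The subalgebra $\Ad f(\fh\oplus\fz)$ is the sum of the generalized eigenspaces of $\Ad g$ with eigenvalues near $1$, so it is determined by $g$. These eigenvalues determine $\lambda$ up to sign and complex conjugation, and hence determine $\Phi$. The logarithm of the hyperbolic part of $g$ splits canonically as $Y+Y'$, with $Y$ in the derived algebra and $Y'$ in the centre of this subalgebra. The pair $(Y,Y')$ is conjugate to $(\ell\xi,\zeta_s)$. Alignment is thus a condition on the joint eigenvalues of $\ad Y$ and $\ad Y'$. This proves the first statement.

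Alignment is clearly open. Suppose that $g$ is a limit of aligned elements but is not aligned. By the symmetries above, $\ell\xi+\zeta_s$ has non-negative eigenvalues on the nilradical of $P$, and one of them is zero. Conjugating in the Levi factor of $P$, we can make this vector dominant. It is then the Jordan projection of $g$, and some root in $\Theta$ vanishes on it. So $g$ is not $P$-proximal.

Finally, the eigenspaces with $\mu\ne0$ generate the simple algebra $\fg$. So the corresponding $\varphi$ span $\fz_s^*$, which gives the last statement.
\end{proof}

\subsection{Separating the branches}

\begin{proof}[Proof of Theorem \ref{B}]
For $\kappa=4$ the group $\langle x,y\rangle$ is a lattice in $\SL(2,\R)$, so it cannot have infinite index in a discrete subgroup of $\SL(2,\R)$. Hence
\begin{equation}\label{real}
(x,\ y,\ u^{-r}yu^r)\ \text{ is not free and discrete for any }r\in\R.
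\end{equation}
This condition depends only on $r$ modulo $1$. By Proposition \ref{closed} it persists for some $\kappa>4$, which we fix.

Take $M=1$, so that $w=x$ and $y=s^{-1}ws$ in $\Gamma_1$. If $\Gamma$ is a surface group, choose $e$ so that $\Gamma=\Gamma_1$. If $\Gamma$ is free, take $e=1$ and realize $\Gamma$ as a subgroup of $\Gamma_1$ containing the rank two free group $\langle w,s\rangle$.

Let $I=4^{e+1}n$ and $\tau=4RI$. Consider the necklaces $\alpha_j=u^j$ and $\beta_j=u^{j+i\tau}$, with representation $\sigma_\infty$, and put $\rho=\sigma_\infty^\chi|_\Gamma$. For $0\le l<I$ the pair $(1,u^{i\tau})$ is $t_l$-separated, where
\[t_l=u^{i\tau/(l+1/2)}.\]
Proposition \ref{fill} gives $I$ sequences $(\sigma_{l,T})_T$ converging to $\sigma_\infty$, each contained in one component of the space of convex cocompact representations. Quasi-Fuchsian space is connected \cite{Bers}, and a representation has at most $4^{e+1}$ lifts to $\SL(2,\C)$. So at least $n$ of the sequences lie in a common component. After twisting by $\chi$ and restricting to $\Gamma$, these lie in one component $\mathcal C$ of $\mathcal A_P$. The elements $\sigma_{l,T}^\chi(w)$ are aligned, with $\Phi=\tau/(l+1/2)$.

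Let $U_0\subset\AH(\Gamma,G)$ be the image of a small open neighbourhood of $\rho$. Let $U_1$ be the set of $[\sigma]\in U_0\cap\mathcal A_P$ for which $\sigma(w)$ is aligned. By Proposition \ref{aligned}, $U_1$ is open and closed in $U_0\cap\mathcal A_P$, and $[\sigma]\mapsto\Phi(\sigma(w))$ is a continuous function on it. It suffices to show that, for small $U_0$, this function omits the values $\tau/p$ for $p=1,\dots,I$. Indeed, the $I$ sequences then lie in pairwise disjoint open and closed subsets of $U_0\cap\mathcal A_P$, and every neighbourhood of $[\rho]$ meets all of the sequences.

Suppose instead that $\rho_j\to\rho$ are discrete and faithful, with $\rho_j(w)$ aligned and $\Phi(\rho_j(w))=\tau/p$. Conjugating by elements tending to $1$, we may write
\[\rho_j(w)=\iota(\exp X_j)\exp(\zeta_j)k,\]
where $X_j\to\log u$ has eigenvalues $\pm\lambda_j/2$. Choose the sign of $\lambda_j$ so that $\Im(2\pi i/\lambda_j)=-\tau/p$, and let $m_j$ be an integer nearest to $\Re(2\pi i/\lambda_j)$. Along a subsequence,
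\[(\exp X_j)^{m_j}=-\exp\big((m_j-2\pi i/\lambda_j)X_j\big)\longrightarrow-u^{r+i\tau/p}\]
for some real $r$. We have $m_j=O(|\lambda_j|^{-1})$ and $\ell_j=O(|\lambda_j|^2)$. By Proposition \ref{aligned}, the split part of $m_j\zeta_j$ tends to zero. So $\rho_j(w)^{m_j}$ subconverges to an element of $Z_G(k)$ acting on $\fh$ as $\Ad u^{r+i\tau/p}$.

The triple $(x,\,y,\,w^{-pm_j}sxs^{-1}w^{pm_j})$ is a free basis of the subgroup $\langle x,y\rangle*_{\langle w\rangle}s\langle x,y\rangle s^{-1}$ of $\Gamma$. By Proposition \ref{closed}, the limit of its images under $\rho_j$ is free and discrete. Since $\sigma_\infty(sxs^{-1})=u^{i\tau}yu^{-i\tau}$, this limit is
\[\big(\iota(x)k,\ \ \iota(y)k,\ \ \iota(u^{-pr}yu^{pr})k\big).\]
The element $k$ lies in a compact group commuting with $\iota(H)$. So the triple $(x,y,u^{-pr}yu^{pr})$ is also free and discrete, contradicting \eqref{real}.
\end{proof}

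\begin{thebibliography}{McM99}
\bibitem[AC96]{AC} J. W. Anderson and R. D. Canary, \emph{Algebraic limits of Kleinian groups which rearrange the pages of a book}, Invent. Math. 126 (1996).
\bibitem[Ber60]{Bers} L. Bers, \emph{Simultaneous uniformization}, Bull. Amer. Math. Soc. 66 (1960).
\bibitem[BF26]{BF} M. Bobb and J. Farre, \emph{Boundary of Anosov coaffine representations}, arXiv:2610.14897.
\bibitem[BPS19]{BPS} J. Bochi, R. Potrie and A. Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019).
\bibitem[Bro11]{Bro} K. Bromberg, \emph{The space of Kleinian punctured torus groups is not locally connected}, Duke Math. J. 156 (2011).
\bibitem[BH01]{BH} K. Bromberg and J. Holt, \emph{Self-bumping of deformation spaces of hyperbolic 3-manifolds}, J. Differential Geom. 57 (2001).
\bibitem[GH90]{GH} \'E. Ghys and P. de la Harpe (eds.), \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser, 1990.
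\bibitem[Gol84]{Gol} W. M. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).
\bibitem[GM87]{GM} W. M. Goldman and J. J. Millson, \emph{Local rigidity of discrete groups acting on complex hyperbolic space}, Invent. Math. 88 (1987).
\bibitem[GLT88]{GLT} M. Gromov, H. B. Lawson and W. Thurston, \emph{Hyperbolic 4-manifolds and conformally flat 3-manifolds}, Publ. Math. IH\'ES 68 (1988).
\bibitem[GW12]{GW} O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).
\bibitem[J\o r73]{Jor} T. J\o rgensen, \emph{On cyclic groups of M\"obius transformations}, Math. Scand. 33 (1973).
\bibitem[KLP18]{KLP} M. Kapovich, B. Leeb and J. Porti, \emph{A Morse lemma for quasigeodesics in symmetric spaces and euclidean buildings}, Geom. Topol. 22 (2018).
\bibitem[Kna02]{Kna} A. W. Knapp, \emph{Lie groups beyond an introduction}, 2nd ed., Birkh\"auser, 2002.
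\bibitem[Mag12]{Mag} A. D. Magid, \emph{Deformation spaces of Kleinian surface groups are not locally connected}, Geom. Topol. 16 (2012).
\bibitem[MP20]{MP} S. Maloni and M. B. Pozzetti, \emph{Geometric limits of cyclic subgroups of $\SO_0(1,k+1)$ and $\SU(1,k+1)$}, arXiv:2008.11653.
\bibitem[McM98]{McM} C. T. McMullen, \emph{Complex earthquakes and Teichm\"uller theory}, J. Amer. Math. Soc. 11 (1998).
\bibitem[McM99]{McM2} C. T. McMullen, \emph{Hausdorff dimension and conformal dynamics I: Strong convergence of Kleinian groups}, J. Differential Geom. 51 (1999).
\bibitem[Pal61]{Pal} R. S. Palais, \emph{On the existence of slices for actions of non-compact Lie groups}, Ann. of Math. 73 (1961).
\bibitem[Wei25]{Wei} T. Weisman, \emph{Dehn filling in semisimple Lie groups}, arXiv:2502.17592.
\end{thebibliography}
\end{document}
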